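\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Cooc}{C_c^\infty}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\pos}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Green-hyperbolic operators and the Velo--Zwanziger problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Green-hyperbolic operators, higher spin, external field problem, causality, superconvergence}

\begin{document}

\begin{abstract}
The Velo--Zwanziger problem asks for a relativistic wave equation which describes a massive charged particle of spin greater than one and stays causal and free of ghosts in an external electromagnetic field.
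We show that there is none.
The equation may have any finite order and any finite number of components, it may describe several massive particles, and it may depend on finitely many derivatives of the field in any smooth covariant way.
Causality means Green hyperbolicity and is required for weak fields only.
For half-integer spin, positivity is assumed for the free equation alone.
For integer spin we assume that the energy stays nonnegative in weak magnetostatic and null fields.
The bound on the spin is sharp.
\end{abstract}

\maketitle

\section*{Introduction}

A charged particle of spin $0$, $\frac12$ or $1$ can be placed in an external electromagnetic field by replacing the partial derivatives in its wave equation with covariant ones.
For higher spin this procedure, studied by Fierz and Pauli \cite{FP39}, runs into trouble.
Johnson and Sudarshan \cite{JS61} found that the anticommutator of the spin-$\frac32$ field loses its positivity.
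Velo and Zwanziger \cite{VZ69a,VZ69b} found that its wave fronts outrun light in arbitrarily weak fields, and that spin $2$ has similar defects.
Now one particle can be described by many equations, and each of them can be coupled to the field in many ways.
Whether some choice is free of these defects is known as the Velo--Zwanziger problem; see Wightman's lectures \cite{W78} for its classical formulation.

Large families of nonminimal couplings of the Rarita--Schwinger equation are known to fail \cite{DPW00}.
There are causal equations for constant fields \cite{AN89,PR09b}, and there are causal equations for all fields if one accepts an indefinite inner product \cite{H71}.
Arguments based on scattering amplitudes indicate that isolated particles of higher spin admit only an effective description \cite{PR09a,BPRS25}.
We are not aware of an earlier theorem that covers all equations.

This paper proves such a theorem.
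\emph{In a causal and ghost-free linear theory of finitely many massive particles, every particle of spin greater than one is electrically neutral} (Theorem~\ref{thm:main}).
The difficulty with a general treatment is that the equations contain constraints.
Their principal symbols are degenerate, and the characteristics have had to be found case by case.
We avoid characteristics altogether by using B\"ar's theory of Green-hyperbolic operators \cite{B15}.
Its central idea is that a causal operator is invertible on the sections with past-compact support, and that uniqueness, continuity and duality of the Green's operators follow from this without any knowledge of the symbol.

The first section recalls these facts and compares the Green's operators of two operators which agree in some region.
The second section defines the theories under consideration and gives examples.

In the third section we turn to potentials of the form $H(y)\,du$, where $u$ is a null coordinate and $H$ is a compactly supported function of the transverse coordinates.
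Boost covariance provides a grading, and with its help the operator can be inverted as a formal power series.

The fourth section contains the analytic part of the proof.
A source outside the support of $H$ which is long in one null direction and thin in the other does not feel the potential.
If its boost weight is below $-1$, its norm tends to zero so fast that a coefficient of the formal inverse must vanish.
This is a position-space form of a superconvergence sum rule.
Such sum rules for particles with spin go back to \cite{AFRF66}.
The use of null backgrounds and positivity to constrain couplings is familiar from \cite{AADNR06,CEMZ16,KKSZ20}, and the counting of weights recalls \cite{WW80}.
Here no properties of a scattering matrix are assumed.

In the last section we compute the coefficient in question and find a nonzero multiple of the charge.
We close with some consequences and with a list of what the theorem does not cover.

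\section{Green's Operators on Minkowski Space}

\subsection{Notation}
Let $M=\R^4$ be Minkowski space with signature $(-+++)$.
We use the coordinates $t=x^0$, $u=x^0-x^3$, $v=x^0+x^3$ and $y=(y^1,y^2)=(x^1,x^2)$, so that the metric is $-du\,dv+|dy|^2$.
The causal future and past of a set are denoted by $J^\pm$.
Along a future-directed causal curve the increments of the coordinates satisfy
\begin{equation}\label{eq:cone}
\Delta u\ge0,\qquad \Delta v\ge0,\qquad |\Delta y|^2\le\Delta u\,\Delta v .
\end{equation}

Let $V$ be a finite-dimensional complex vector space with a nondegenerate, possibly indefinite Hermitian form $\<\cdot,\cdot\>$, antilinear in the first argument.
By sections we mean smooth maps $M\to V$, and test sections are those with compact support.
We put
\[
(F',F):=\int_M\<F',F\>\,du\,dv\,dy
\]
whenever the supports meet in a compact set.
The supremum over $M$ of all partial derivatives of $F$ up to order $k$, taken in some auxiliary norm, is written $\|F\|_k$.

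\subsection{Green hyperbolicity}
A formally selfadjoint differential operator $P$ is \emph{Green hyperbolic} if there are linear maps $G_\pm:\Cooc(M,V)\to C^\infty(M,V)$ with
\[
PG_\pm F=G_\pm PF=F,\qquad \supp(G_\pm F)\subset J^\pm(\supp F)
\]
for all test sections $F$.
We write $G:=G_+-G_-$.
A closed set is \emph{past compact} if it meets each $J^-(x)$ in a compact set.
This holds for every closed set on which $t$ is bounded below.

\begin{thm}[{\cite[Thm.~3.8, Cor.~3.11, Cor.~3.12, Lemma~3.21]{B15}}]\label{thm:baer}
Let $P$ be formally selfadjoint and Green hyperbolic.
\begin{enumerate}[(i)]
\item The operators $G_\pm$ are unique and continuous.
\item The operator $P$ is bijective on the sections with past-compact support.
Its inverse extends $G_+$, will also be called $G_+$, and has the same support property.
\item If $F'$ is a test section and $F$ has past-compact support, then $(F',G_+F)=(G_-F',F)$.
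\end{enumerate}
\end{thm}

In particular $G$ is formally skew-adjoint.
Moreover, $G_\pm$ commute with all translations which commute with $P$.

\subsection{Comparison of two operators}
Let $P$ and $P'$ be formally selfadjoint and Green hyperbolic, with Green's operators $G_\pm$ and $G'_\pm$.

\begin{lem}\label{lem:local}
Let $F$ and $F'$ be test sections.
If the coefficients of $P$ and $P'$ agree on $J^\pm(\supp F)\cap J^\mp(\supp F')$, then $(F',G_\pm F)=(F',G'_\pm F)$.
\end{lem}

\begin{proof}
We treat the upper sign.
The supports of $G'_-F'$ and $G_+F$ meet in a compact set on which $P=P'$.
Hence
\[
(F',G_+F)=(G'_-F',P'G_+F)=(G'_-F',PG_+F)=(G'_-F',F)=(F',G'_+F).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:persist}
Suppose that $P=P'$ on $\{t<t_0\}$ and that $i(F,G'F)\ge0$ for all test sections $F$.
Then $i(F,GF)\ge0$ for all test sections $F$.
\end{lem}

\begin{proof}
Choose $t_1<t_0$ with $\supp F\subset\{t>t_1\}$.
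Let $\vartheta$ be a smooth function of $t$ which vanishes for $t\le t_1-1$ and equals $1$ for $t\ge t_1$.
Then $\vartheta G_-F$ is a test section, and $\tilde F:=F-P(\vartheta G_-F)$ is supported in $\{t_1-1\le t\le t_1\}$.
Since $GP=PG=0$ on test sections, we have $(F,GF)=(\tilde F,G\tilde F)$.
By Lemma~\ref{lem:local} this equals $(\tilde F,G'\tilde F)$.
\end{proof}

\section{Charged Fields}

\subsection{Definition}
Let $\rho$ be a representation of $\mathrm{SL}(2,\C)$ on $V$ which preserves $\<\cdot,\cdot\>$.
The group acts on sections by $(T_\Lambda F)(x)=\rho(\Lambda)F(\Lambda^{-1}x)$ and on covectors and one-forms by push-forward $\Lambda_*$.
Let $Q$ be a selfadjoint endomorphism of $V$ which commutes with $\rho$ and is diagonalizable with real eigenvalues.
It is the charge operator.

Fix an integer $N$ and a number $\varepsilon>0$, however large and small.
A smooth real one-form $A$ on $M$ is called a \emph{weak potential} if $\|A\|_N<\varepsilon$.

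\begin{dfn}\label{def:field}
A \emph{massive charged field} assigns to each weak potential $A$ a formally selfadjoint operator
\[
P[A]=\sum_{|\alpha|\le N}c_\alpha\big(j^NA(x)\big)\,\partial^\alpha ,
\]
where the $c_\alpha$ are smooth $\mathrm{End}(V)$-valued functions of the $N$-jet of $A$, such that the following holds:
\begin{enumerate}[(i)]
\item\label{f1} $T_\Lambda P[A]T_\Lambda^{-1}=P[\Lambda_*A]$ whenever both potentials are weak;
\item\label{f2} $P[A+d\varphi]=e^{i\varphi Q}P[A]e^{-i\varphi Q}$ whenever both potentials are weak;
\item\label{f3} there are distinct numbers $m_1,\dots,m_r>0$ and an $\mathrm{End}(V)$-valued polynomial $\Pi$ with
\[
\Pi(\zeta)P_0(\zeta)=\prod_{j=1}^r(\zeta^2-m_j^2)\cdot\id .
\]
\end{enumerate}
Here $P_0:=P[0]$, the polynomial $P_0(\zeta)$ is defined by $P_0(e^{\zeta\cdot x}w)=e^{\zeta\cdot x}P_0(\zeta)w$ for complex covectors $\zeta$, and $\zeta^2$ is the complex bilinear Minkowski square.
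\end{dfn}

Condition \eqref{f3} is the usual requirement that the free equation have a Klein--Gordon divisor.
Auxiliary components, constraints and nonpolynomial couplings are all admitted.

The eigenspaces of $\rho(-1)$ are orthogonal and are preserved by every $P[A]$.
We therefore assume that the field is either \emph{fermionic}, $\rho(-1)=-\id$, or \emph{bosonic}, $\rho(-1)=\id$.
We put $\kappa:=0$ in the first case and $\kappa:=1$ in the second.

\begin{dfn}
The field \emph{contains a particle} of mass $m\in\{m_1,\dots,m_r\}$, spin $S$ and charge $q$ if the $\mathrm{SU}(2)$-module $\ker P_0(im\,dt)\cap\ker(Q-q)$ contains the irreducible representation of dimension $2S+1$.
\end{dfn}

\subsection{Causality and positivity}

\begin{dfn}
The field is \emph{causal} if $P[A]$ is Green hyperbolic for every weak potential $A$ with compact support.
\end{dfn}

\begin{lem}\label{lem:allweak}
If the field is causal, then $P[A]$ is Green hyperbolic for every weak potential $A$.
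\end{lem}

\begin{proof}
Let $\beta\in\Cooc(M,[0,1])$ equal $1$ near the origin and put $A_R(x):=\beta(x/R)A(x)$.
This potential is weak for large $R$.
Let $F$ be a test section.
By Lemma~\ref{lem:local} the restriction of $G_\pm[A_R]F$ to any bounded open set is independent of $R$ for large $R$.
Define $G_\pm[A]F$ as the limit.
The defining properties of Green's operators pass to it.
\end{proof}

\begin{dfn}\label{def:ghost}
A causal field is \emph{ghost-free} if the following holds for all test sections $F$, possibly after a change of the overall sign of $P$.
\begin{enumerate}[(i)]
\item In the fermionic case, $i(F,G[0]F)\ge0$.
\item In the bosonic case, $(F,\partial_kG[A]F)\ge0$ for every constant future-directed causal vector $k$ and every weak potential with $\partial_kA=0$ and $A(k)=0$.
\end{enumerate}
\end{dfn}

The first condition is the positivity of the free anticommutator.
The second says that the conserved energy associated with $k$ is nonnegative on the solution $G[A]F$.
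For timelike $k$ the potentials in question are the magnetostatic ones.
We will only use lightlike $k$.

\begin{lem}\label{lem:fermi}
For a causal and ghost-free fermionic field we have $i(F,G[A]F)\ge0$ for all weak potentials $A$ and all test sections $F$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:persist} to $P[A_R]$ and $P_0$, and let $R\to\infty$.
\end{proof}

\subsection{Examples}

\begin{ex}
The minimally coupled massive Dirac operator is Green hyperbolic because its square is a wave operator \cite[Cor.~3.15]{B15}.
It is ghost-free, see \cite{BG12}.
Twisting it with the $n$-th tensor power of $T^*M$ gives a causal field which contains a charged particle of spin $n+\frac12$.
For $n\ge1$ this field is not ghost-free, because the invariant form on the tensor factor is indefinite.
\end{ex}

\begin{ex}
The minimally coupled massive Rarita--Schwinger operator has a positive free anticommutator and contains a charged particle of spin $\frac32$.
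It is not causal \cite{VZ69a}.
\end{ex}

\begin{ex}\label{ex:proca}
Put $d_A:=d-iqA\wedge$ and let $\delta_A$ be its formal adjoint.
The charged Proca operator $P[A]=\delta_Ad_A+m^2$ on complex one-forms defines a field with a particle of spin $1$ and charge $q$.
It is known to be causal \cite{VZ69b,FK25}, and we recall why.
With $\Box_A:=\delta_Ad_A+d_A\delta_A$, consider
\[
L(W,Y):=\big(\Box_AW+m^2W+m^{-2}d_A\delta_A^2Y,\;\Box_AY+m^2d_AW-\delta_Ad_A^2W\big)
\]
on pairs of a one-form and a two-form.
Since $d_A^2$ and $\delta_A^2$ have order zero, $L$ is a wave operator and hence Green hyperbolic \cite[Ex.~3.3]{B15}.
If $F=P[A]W$, then
\[
L(W,d_AW)=(F+m^{-2}d_A\delta_AF,\;d_AF).
\]
Thus the Green's operators of $L$ yield left inverses of $P[A]$ on sections with past-compact and with future-compact support.
Their formal adjoints are right inverses, and all of them have the required support properties.

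The quantity in Definition~\ref{def:ghost}~(ii) is a positive multiple of the flux of $T(k,\cdot)$ through $\{t=0\}$, where $T$ is the stress tensor of the solution.
It satisfies the dominant energy condition, so the field is ghost-free.
\end{ex}

\section{Null Backgrounds}

From now on we fix a causal and ghost-free massive charged field.
We also fix a weak potential
\[
A=H(y)\,du,\qquad H\in\Cooc(\R^2,\R).
\]
We write $P$ and $G_\pm$ for $P[A]$ and $G_\pm[A]$.
A superscript $0$ indicates the corresponding object for the potential $0$.
All these operators commute with translations in $u$ and $v$.
The vector $\partial_v$ is future-directed lightlike and $A(\partial_v)=0$.
Therefore, by Definition~\ref{def:ghost} and Lemma~\ref{lem:fermi},
\[
\pos{F'}{F}:=i^{1-\kappa}(F',\partial_v^\kappa GF)
\]
is a positive semidefinite Hermitian form on test sections, and so is $\pos{\cdot}{\cdot}^0$.

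\subsection{Boost weights}
The boosts $(u,v,y)\mapsto(u/\lambda,\lambda v,y)$, $\lambda>0$, lift to a one-parameter group in $\mathrm{SL}(2,\C)$.
It acts on $V$ by $\lambda^B$, where $B$ is diagonalizable.
The eigenvalues of $B$ lie in $\Z$ if $\kappa=1$ and in $\Z+\frac12$ if $\kappa=0$.
Put $V_j:=\ker(B-j)$.
Then $\<V_j,V_{j'}\>=0$ unless $j+j'=0$.

The boosts multiply $du$ by $\lambda$ and $dv$ by $\lambda^{-1}$.
On sections they act by
\[
(T_\lambda F)(u,v,y)=\lambda^BF(\lambda u,v/\lambda,y),
\]
so that $T_\lambda\partial_uT_\lambda^{-1}=\lambda^{-1}\partial_u$ and $T_\lambda\partial_vT_\lambda^{-1}=\lambda\partial_v$.
They preserve $(\cdot,\cdot)$ and commute with $G^0$.
Hence
\begin{equation}\label{eq:scaling}
\pos{T_\lambda F}{T_\lambda F}^0=\lambda^{-\kappa}\pos{F}{F}^0 .
\end{equation}

\begin{lem}\label{lem:grading}
There is a finite decomposition $P=P_0+P_1+P_2+\cdots$ with $P_0=P[0]$ and $P_1=\frac{d}{d\lambda}\big|_{\lambda=0}P[\lambda A]$ which has the following property.
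The coefficient of $\partial_u^a\partial_v^b$ in $P_n$ is a differential operator in $y$ which maps $V_j$-valued functions to $V_{j+n+a-b}$-valued functions, for every $j$.
\end{lem}

\begin{proof}
Split the coefficient of $\partial_u^a\partial_v^b$ in $P$ according to the amount by which it shifts the weight.
This gives a finite sum $P=\sum_{n\in\Z}P_n$ with the stated mapping property, and $T_\lambda P_nT_\lambda^{-1}=\lambda^nP_n$.
For $0<\lambda\le1$ covariance gives
\[
P[\lambda A]=T_\lambda PT_\lambda^{-1}=\sum_n\lambda^nP_n .
\]
The left-hand side is smooth at $\lambda=0$.
So $P_n=0$ for $n<0$, and $P_0$ and $P_1$ are as claimed.
\end{proof}

\subsection{The formal inverse}
Let $\Sw$ be the Schwartz space of $V$-valued functions of $y$.
Replacing $\partial_u$ and $\partial_v$ by real indeterminates $\sigma$ and $\tau$ turns $P$ and $P_n$ into operators $\hat P(\sigma,\tau)$ and $\hat P_n(\sigma,\tau)$ on the space $\Sw[[\sigma,\tau]]$ of formal power series.
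The formal adjoint of $\hat P_0(\sigma,\tau)$ with respect to $\int\<\cdot,\cdot\>\,dy$ is $\hat P_0(-\sigma,-\tau)$.

\begin{lem}\label{lem:formal}
The operators $\hat P_0(\sigma,\tau)$ and $\hat P(\sigma,\tau)$ are invertible on $\Sw[[\sigma,\tau]]$.
\end{lem}

\begin{proof}
It suffices to invert the constant terms on $\Sw$.
The operator $\hat P_0(0,0)$ is the Fourier multiplier $P_0(i\omega\cdot dy)$, $\omega\in\R^2$.
Its inverse is the multiplier $\Pi(i\omega\cdot dy)/\prod_j(-|\omega|^2-m_j^2)$, which preserves $\Sw$.
Both commute with $B$.
By Lemma~\ref{lem:grading} the difference $\hat P(0,0)-\hat P_0(0,0)$ strictly raises the weight.
Hence $\hat P_0(0,0)^{-1}\hat P(0,0)-\id$ is nilpotent.
\end{proof}

We say that $z=\sum_bz^{(b)}\tau^b\in\Sw[[\tau]]$ has \emph{weight} $j$ if each $z^{(b)}$ takes values in $V_{j-b}$.
The operator $\hat P_n(0,\tau)$ raises the weight by $n$, and $\hat P_0(0,\tau)^{-1}$ preserves it.
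If $z$ and $z'$ have weights $j$ and $j'$, then
\begin{equation}\label{eq:weightpair}
\int\<z'(-\tau),z(\tau)\>\,dy\quad\text{is a multiple of }\tau^{j+j'} .
\end{equation}

\subsection{Probes}

\begin{dfn}
A \emph{probe of weight $j$} is a polynomial $\Phi(\tau)=\sum_bf_b\tau^b$ of weight $j$ whose coefficients $f_b$ have compact support in $\R^2\setminus\supp H$.
\end{dfn}

A probe turns a function $g\in\Cooc(\R^2)$ of $(u,v)$ into the test section $\Phi g:=\sum_bf_b(y)\,\partial_v^bg(u,v)$.
The formal adjoint of this map is
\[
\Phi^*F=\sum_b(-\partial_v)^b\int\<f_b,F\>\,dy .
\]
For $g_L(u,v):=g(u/L,Lv)$ we have $\Phi g_L=L^jT_{1/L}\Phi g$.
Thus \eqref{eq:scaling} gives
\begin{equation}\label{eq:probescaling}
\pos{\Phi g_L}{\Phi g_L}^0=L^{2j+\kappa}\pos{\Phi g}{\Phi g}^0\qquad\text{for all }L>0 .
\end{equation}

Let $\Phi$ and $\Psi$ be two probes.
The operators $\Psi^*\partial_v^\kappa G_\pm\Phi$ are continuous and commute with translations.
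So there are distributions $K_\pm$ on $\R^2$ with
\[
\Psi^*\partial_v^\kappa G_\pm\Phi g=K_\pm*g ,
\]
and we put $K:=K_+-K_-$.
The formal counterpart of $K_+$ is given by the numbers $c_{ab}$ in
\begin{equation}\label{eq:cab}
\sum_{a,b\ge0}c_{ab}\,\sigma^a\tau^b:=\int\big\<\Psi(-\tau),\hat P(\sigma,\tau)^{-1}\Phi(\tau)\big\>\,dy .
\end{equation}
Let $d_0>0$ be smaller than the distance from $\supp H$ to the supports of the coefficients of both probes.
Rectangles in the $(u,v)$-plane will have sides parallel to the axes.

\begin{lem}\label{lem:support}
\begin{enumerate}[(i)]
\item If $g$ is supported in a rectangle of area less than $d_0^2$, then $\pos{\Phi g}{\Phi g}=\pos{\Phi g}{\Phi g}^0$, and likewise for $\Psi$.
\item The distributions $K_\pm$ and $K_\pm^0$ are supported in $\{\pm u\ge0,\ \pm v\ge0\}$.
\item The difference $K_+-K_+^0$ is supported in $\{v>0,\ uv\ge d_0^2\}$.
\end{enumerate}
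\end{lem}

\begin{proof}
Assertion (ii) follows from \eqref{eq:cone}.
Let $g$ and $g'$ be supported in one rectangle of area less than $d_0^2$, and let $F$ and $F'$ be obtained from them by applying either probe.
By \eqref{eq:cone}, $y$ changes by less than $d_0$ along any causal curve joining the supports of $F$ and $F'$.
So $A$ vanishes near all such curves.
Lemma~\ref{lem:local} shows that $(F',\partial_v^\kappa G_\pm F)=(F',\partial_v^\kappa G^0_\pm F)$.
This gives (i).
It also gives (iii), because each point with $u,v\ge0$ and $uv<d_0^2$ lies, together with the origin, in the interior of such a rectangle.
\end{proof}

\section{A Sum Rule}

We keep the probes $\Phi$ and $\Psi$.
The three lemmas of this section hold for the potential $0$ as well, with the same proofs.

\subsection{Polynomial growth}
Green hyperbolicity by itself says nothing about the size of $G_+$ at large distances.
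Positivity does.

\begin{lem}\label{lem:growth}
There are constants $C$ and $k_0$ such that
\[
\big|(\Psi^*\partial_v^\kappa G_+F)(0,0)\big|\le CR^4\|F\|_{k_0}
\]
for all $R\ge1$ and all sections $F$ supported in $\{|u|\le R,\ |v|\le R\}$.
\end{lem}

Such a section has past-compact support, so $G_+F$ is defined by Theorem~\ref{thm:baer}~(ii).

\begin{proof}
All balls in this proof are Euclidean.

(a)
There are $C$ and $k$ such that
\begin{equation}\label{eq:ball}
|(F',\partial_v^\kappa G_\pm F)|\le C\|F'\|_k\|F\|_k
\end{equation}
whenever $F$ and $F'$ are supported in a common ball of radius $10$.
Indeed, by translation invariance we may assume that $u=v=0$ at the center.
If the center is far enough from $\supp A$, then Lemma~\ref{lem:local} lets us replace $G_\pm$ by $G_\pm^0$, which commute with all translations.
The remaining balls lie in one compact set.
In both cases \eqref{eq:ball} follows from the continuity of the Green's operators.

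(b)
The estimate \eqref{eq:ball} also holds for $G_+$ if $F$ and $F'$ are supported in two arbitrary unit balls.
Suppose first that the $t$-coordinates of the centers differ by more than $2$.
Then $(F',\partial_v^\kappa G_+F)$ either vanishes or equals $(F',\partial_v^\kappa GF)$.
In the latter case its modulus is at most $\pos{F'}{F'}^{1/2}\pos{F}{F}^{1/2}$ by the Cauchy--Schwarz inequality, and (a) bounds both factors.
If the $t$-coordinates differ by at most $2$, then either the balls are causally unrelated and the pairing vanishes, or they lie in a common ball of radius $10$.

(c)
Now let $F$ be as in the lemma and let $g$ be supported in the unit disc.
By Theorem~\ref{thm:baer}~(iii), only the part of $F$ in $J^-(\supp\Psi g)$ contributes to $(\Psi g,\partial_v^\kappa G_+F)$.
By \eqref{eq:cone} this part is covered by $O(R^4)$ unit balls.
Put $h:=\Psi^*\partial_v^\kappa G_+F$.
Derivatives $\partial^\gamma$ with respect to $(u,v)$ commute with $G_+$.
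So (b) and a uniform partition of unity give
\[
\Big|\int\bar g\,\partial^\gamma h\,du\,dv\Big|\le C_\gamma R^4\|g\|_{k'}\|F\|_{k+|\gamma|}
\]
for all $\gamma$, with $k':=k+\deg\Psi$.
Using $|\gamma|\le k'+4$ we obtain a bound for $h$ in $H^2$ near the origin, and hence for $h(0,0)$.
\end{proof}

\subsection{Moments}
Fix an even function $\chi\in\Cooc((-1,1))$ which equals $1$ on $[-\frac12,\frac12]$.
For $\ell\ge1$ put
\[
\theta_\ell(u,v):=v^{1+\kappa}\chi(u/\ell^2)\,\chi(v/\ell).
\]

\begin{lem}\label{lem:moment}
We have $(K_+*\theta_\ell)(0,0)\to(1+\kappa)!\,c_{01}$ as $\ell\to\infty$.
\end{lem}

\begin{proof}
Write $\hat P(\sigma,\tau)^{-1}\Phi(\tau)=\sum z_{ab}\sigma^a\tau^b$ with $z_{ab}\in\Sw$.
Fix $n\ge\max\{10,\deg\Phi\}$ and put
\[
Z:=\sum_{a+b\le n}z_{ab}(y)\,\partial_u^a\partial_v^b\theta_\ell(u,v).
\]
Then $PZ=\Phi\theta_\ell+E$.
Here $E$ is a finite sum of terms $r_{ab}(y)\,\partial_u^a\partial_v^b\theta_\ell$ with $a+b>n$, and the $r_{ab}\in\Sw$ do not depend on $\ell$.
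The derivatives of $\theta_\ell$ of order greater than $n$ are $O(\ell^{1-n})$.
Hence $\|E\|_{k_0}=O(\ell^{1-n})$.

Both $Z$ and $E$ are supported in $\{|u|\le\ell^2,\ |v|\le\ell^2\}$.
Theorem~\ref{thm:baer}~(ii) therefore gives the exact identity $G_+\Phi\theta_\ell=Z-G_+E$.
By Lemma~\ref{lem:growth},
\[
(K_+*\theta_\ell)(0,0)=(\Psi^*\partial_v^\kappa Z)(0,0)+O(\ell^{9-n}).
\]
The function $\Psi^*\partial_v^\kappa Z$ is a linear combination of the derivatives $\partial_u^a\partial_v^{b+\kappa}\theta_\ell$, with coefficient $c_{ab}$ when $a+b\le n$.
Since $\theta_\ell=v^{1+\kappa}$ near the origin, only $(a,b)=(0,1)$ contributes there.
\end{proof}

\subsection{Spectral measures}
The Bochner--Schwartz theorem states that a positive definite distribution on $\R^2$ is the Fourier transform of a positive tempered measure \cite[Ch.~II, \S3]{GV64}.
Let $\hat g(\xi,\eta):=\int e^{-i(\xi u+\eta v)}g\,du\,dv$.
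We apply the theorem to all linear combinations of $\Phi$ and $\Psi$ and polarize.
This yields positive tempered measures $\mu_\Phi$, $\mu_\Psi$ and a complex tempered measure $\mu$ with
\[
\pos{\Phi g}{\Phi g}=\int|\hat g|^2d\mu_\Phi,\qquad
\pos{\Psi g}{\Psi g}=\int|\hat g|^2d\mu_\Psi,\qquad
i^{1-\kappa}(K*g)(0,0)=\int\hat g\,d\mu .
\]
They form a positive semidefinite matrix of measures.
Thus, for nonnegative functions $h_1$ and $h_2$,
\begin{equation}\label{eq:CS}
\int\sqrt{h_1h_2}\,d|\mu|\le\Big(\int h_1\,d\mu_\Phi\Big)^{1/2}\Big(\int h_2\,d\mu_\Psi\Big)^{1/2}.
\end{equation}

\begin{lem}\label{lem:spectral}
If $\Phi$ has weight $j$, then there are constants $C$ and $\nu$ such that
\[
\int\big(1+L|\xi|+|\eta|/L\big)^{-\nu}d\mu_\Phi(\xi,\eta)\le CL^{2j+\kappa}\qquad\text{for all }L>0 .
\]
The analogous statement holds for $\Psi$.
\end{lem}

\begin{proof}
Choose a test function $g$ with integral $1$, supported in a square about the origin which has area less than $d_0^2$ and is so small that $|\hat g|\ge\frac12$ on $[-1,1]^2$.
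For $R\ge1$ and $L>0$ put
\[
g_{R,L}(u,v):=R^2g(Ru/L,RLv).
\]
This function is supported in a rectangle of area less than $d_0^2$.
Its Fourier transform has modulus at least $\frac12$ on the set $\Omega_{R,L}:=\{L|\xi|\le R,\ |\eta|/L\le R\}$.
Lemma~\ref{lem:support}~(i) and \eqref{eq:probescaling} give
\[
\tfrac14\mu_\Phi(\Omega_{R,L})\le\pos{\Phi g_{R,L}}{\Phi g_{R,L}}
=L^{2j+\kappa}\pos{\Phi g_{R,1}}{\Phi g_{R,1}}^0\le CL^{2j+\kappa}R^{\nu-1}
\]
for some $C$ and $\nu$, by the continuity of $G^0$.
Now sum over $R=1,2,4,\dots$.
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}[Sum rule]\label{thm:sumrule}
Let $S>1$ be an eigenvalue of $B$.
If $\Phi$ has weight $-S$ and $\Psi$ has weight $S$, then $c_{01}=c_{01}^0$.
\end{thm}

\begin{proof}
Put $s:=S-\kappa/2$.
Since $S$ is an integer for $\kappa=1$ and a half-integer for $\kappa=0$, we have $s\ge\frac32$.
The function $\theta_\ell$ is even or odd under $(u,v)\mapsto(-u,-v)$.
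By Lemma~\ref{lem:moment} it therefore suffices to show that $(K_+-K_+^0)(\theta_\ell)\to0$.
We write $L:=\ell^2$.

(a)
Let $\psi(v):=\chi(v)-\chi(2v)$ for $v>0$ and $\psi(v):=0$ otherwise.
This is a test function supported in $[\frac14,1]$.
On $\{v>0\}$ we have the locally finite decomposition
\[
\theta_\ell=\sum_{r\in\{\ell,\ell/2,\ell/4,\dots\}}\phi_r,\qquad \phi_r(u,v):=v^{1+\kappa}\chi(u/L)\,\psi(v/r).
\]
On $\supp\phi_r$ we have $uv<Lr$.
By Lemma~\ref{lem:support}~(iii), only the finitely many terms with $Lr\ge d_0^2$ contribute to $(K_+-K_+^0)(\theta_\ell)$.
By Lemma~\ref{lem:support}~(ii), $K_+=K$ and $K_+^0=K^0$ on $\{v>0\}$.
Hence
\begin{equation}\label{eq:dyadic}
\big|(K_+-K_+^0)(\theta_\ell)\big|\le\sum_{d_0^2/L\le r\le\ell}\big(|K(\phi_r)|+|K^0(\phi_r)|\big).
\end{equation}

(b)
Let $\nu$ be large enough for Lemma~\ref{lem:spectral} to apply to both probes and both potentials.
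The function $\phi_r$ is $r^{1+\kappa}$ times a fixed test function of $(u/L,v/r)$.
So
\[
|\hat\phi_r(\pm\xi,\pm\eta)|\le CLr^{2+\kappa}\big(1+L|\xi|+r|\eta|\big)^{-\nu}.
\]
Since $Lr\ge d_0^2$, the right-hand side is at most a constant times
\[
Lr^{2+\kappa}\big(1+L|\xi|+|\eta|/L\big)^{-\nu/2}\big(1+|\xi|/r+r|\eta|\big)^{-\nu/2}.
\]
We use \eqref{eq:CS} and apply Lemma~\ref{lem:spectral} to $\Phi$ with parameter $L$ and to $\Psi$ with parameter $1/r$.
This gives
\[
|K(\phi_r)|\le CLr^{2+\kappa}\cdot L^{-S+\kappa/2}\cdot r^{-S-\kappa/2}
=CL^{1-s}r^{2-s}
=C(Lr)^{3/2-s}\,(r/L)^{1/2}.
\]
The factor $(Lr)^{3/2-s}$ is bounded because $s\ge\frac32$ and $Lr\ge d_0^2$.
The same estimate holds for $K^0$.

(c)
Summing the geometric series in \eqref{eq:dyadic} we find
\[
\big|(K_+-K_+^0)(\theta_\ell)\big|\le C(\ell/L)^{1/2}=C\ell^{-1/2}\longrightarrow0 .\qedhere
\]
\end{proof}

\section{The Velo--Zwanziger Problem}

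\subsection{Static solutions}
Suppose that the field contains a particle of mass $m$, spin $S$ and charge $q$.
We denote the derivative of the polynomial $P_0(\zeta)$ in the direction of a covector $\omega$ by $P_0'(\zeta;\omega)$.
Covariance and formal selfadjointness of $P_0$ mean that
\begin{equation}\label{eq:symbolcov}
P_0(\Lambda_*\zeta)=\rho(\Lambda)P_0(\zeta)\rho(\Lambda)^{-1},\qquad P_0(\zeta)^*=P_0(-\bar\zeta).
\end{equation}
Consider the real covectors $\zeta_\tau:=m\,dy^1+\tau\,dv$.
They satisfy $\zeta_\tau^2=m^2$, and $\zeta_0$ is fixed by the boosts.

\begin{lem}\label{lem:static}
There are vectors $w\in V_{-S}$ and $w'\in V_S$ with
\[
P_0(\zeta_0)w=0,\qquad Qw=qw,\qquad P_0(-\zeta_0)w'=0,\qquad \<w',P_0'(\zeta_0;dy^1)w\>\ne0 .
\]
\end{lem}

\begin{proof}
(a)
The first identity in \eqref{eq:symbolcov} extends by analyticity to the complexification of $\mathrm{SL}(2,\C)$, whose action on $V$ commutes with $Q$.
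There is a complex rotation in the $(x^0,x^1)$-plane which takes $im\,dt$ to $\zeta_0$.
It conjugates the angular momentum in the $(x^1,x^3)$-plane to $B$ or $-B$, since both generators have the eigenvalues $1,0,0,-1$ on covectors.
This angular momentum has the eigenvalues $S$ and $-S$ on $\ker P_0(im\,dt)\cap\ker(Q-q)$.
So we obtain a vector $w\ne0$ as required.

(b)
Differentiate the identity in Definition~\ref{def:field}~\eqref{f3} at $\zeta_0$ in the direction $dy^1$ and apply it to $w$.
Since the masses are distinct,
\[
\Pi(\zeta_0)P_0'(\zeta_0;dy^1)w=2m\prod_{m_j\ne m}(m^2-m_j^2)\cdot w\ne0 .
\]
On the other hand $\Pi(\zeta_0)P_0(\zeta_0)=0$.
Thus $P_0'(\zeta_0;dy^1)w$ is not in the range of $P_0(\zeta_0)$.
By \eqref{eq:symbolcov} this range is the orthogonal space of $\ker P_0(-\zeta_0)$.
So some $w'\in\ker P_0(-\zeta_0)$ pairs nontrivially with $P_0'(\zeta_0;dy^1)w$.
The latter vector lies in $V_{-S}$, and $\ker P_0(-\zeta_0)$ is invariant under $B$.
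Hence we may replace $w'$ by its component in $V_S$.
\end{proof}

Let $n_\tau$ be the one-parameter group of null rotations which fixes $dv$ and $dy^2$ and acts by
\[
dy^1\mapsto dy^1+\tfrac{\tau}{m}\,dv,\qquad du\mapsto du+\tfrac{2\tau}{m}\,dy^1+\tfrac{\tau^2}{m^2}\,dv .
\]
It takes $\zeta_0$ to $\zeta_\tau$.
Conjugation by the boost with parameter $\lambda$ turns $n_\tau$ into $n_{\tau/\lambda}$.
Therefore $\rho(n_\tau)=e^{\tau X}$, where $X$ maps each $V_j$ to $V_{j-1}$.
The functions
\[
U(\tau):=e^{my^1}e^{\tau X}w,\qquad U'(\tau):=e^{-my^1}e^{\tau X}w'
\]
are polynomials in $\tau$, and \eqref{eq:symbolcov} shows that
\begin{equation}\label{eq:U}
\hat P_0(0,\tau)U(\tau)=0,\qquad \hat P_0(0,-\tau)U'(\tau)=0 .
\end{equation}

\begin{lem}\label{lem:vertex}
We have
\[
\big\<e^{\tau X}w',P_0'(\zeta_\tau;du)\,e^{\tau X}w\big\>=-\frac{2\tau}{m}\,\<w',P_0'(\zeta_0;dy^1)w\> .
\]
\end{lem}

\begin{proof}
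By \eqref{eq:symbolcov} and the invariance of the Hermitian form, the left-hand side equals $\<w',P_0'(\zeta_0;\omega)w\>$ with
\[
\omega=(n_{-\tau})_*du=du-\tfrac{2\tau}{m}\,dy^1+\tfrac{\tau^2}{m^2}\,dv .
\]
The vectors $P_0'(\zeta_0;du)w$ and $P_0'(\zeta_0;dv)w$ lie in $V_{-S+1}$ and $V_{-S-1}$, respectively.
Both are orthogonal to $w'\in V_S$.
\end{proof}

\subsection{The bound on the spin}

\begin{thm}\label{thm:main}
If a causal and ghost-free massive charged field contains a particle of spin $S>1$ and charge $q$, then $q=0$.
\end{thm}

\begin{proof}
(a)
Choose $H\in\Cooc(\R^2,\R)$ with $\int H\,dy\ne0$, so small that $A=H\,du$ is weak.
Let $\beta\in\Cooc(\R^2,\R)$ equal $1$ near $\supp H$, and put
\[
\Phi(\tau):=\hat P_0(0,\tau)\big(\beta U(\tau)\big),\qquad \Psi(\tau):=\hat P_0(0,\tau)\big(\beta U'(-\tau)\big).
\]
By \eqref{eq:U} these polynomials vanish near $\supp H$.
They are probes of weights $-S$ and $S$.
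Theorem~\ref{thm:sumrule} shows that $c_{01}=c_{01}^0$.

(b)
We compute both numbers from \eqref{eq:cab} with $\sigma=0$.
Define $z_n\in\Sw[[\tau]]$ by
\[
z_0:=\beta U(\tau),\qquad \hat P_0(0,\tau)z_n:=-\sum_{k=1}^n\hat P_k(0,\tau)z_{n-k}\quad(n\ge1).
\]
Then $z_n$ has weight $n-S$.
As $V$ has only finitely many weights, each power of $\tau$ occurs in only finitely many $z_n$.
So $\sum_nz_n$ is a formal power series, and it equals $\hat P(0,\tau)^{-1}\Phi(\tau)$.
By \eqref{eq:weightpair}, $\int\<\Psi(-\tau),z_n\>\,dy$ is a multiple of $\tau^n$.

For the potential $0$ only $z_0$ is present, so $c_{01}^0=0$.
For the potential $A$ we get
\begin{equation}\label{eq:born}
c_{01}\tau=\int\<\Psi(-\tau),z_1\>\,dy
=\int\<\beta U',\hat P_0(0,\tau)z_1\>\,dy
=-\int\<U',\hat P_1(0,\tau)U\>\,dy .
\end{equation}
In the last step we used that the coefficients of $P_1$ are supported in $\supp H$.

(c)
By Lemma~\ref{lem:grading}, $P_1$ is linear in the jet of $H$.
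Thus $P_1=\sum_\alpha(\partial_y^\alpha H)\,C_\alpha(\partial)$, where the operators $C_\alpha(\partial)$ have constant coefficients and do not depend on $H$.
To find $C_0$, apply Definition~\ref{def:field}~\eqref{f2} to the potential $d(cu)$ with a small constant $c$.
We get $P[c\,du]=e^{icuQ}P_0e^{-icuQ}$.
Since $Q$ commutes with $P_0$, differentiation in $c$ gives
\[
C_0(\zeta)=-iP_0'(\zeta;du)\,Q .
\]
The exponential factors of $U$ and $U'$ cancel in \eqref{eq:born}.
The terms with $\alpha\ne0$ are therefore constant multiples of $\partial_y^\alpha H$ and integrate to zero.
Lemma~\ref{lem:vertex} now yields
\[
c_{01}=-\frac{2iq}{m}\,\<w',P_0'(\zeta_0;dy^1)w\>\int H\,dy .
\]
The left-hand side vanishes by (a) and (b).
The last two factors on the right do not, by Lemma~\ref{lem:static} and the choice of $H$.
Hence $q=0$.
\end{proof}

By Example~\ref{ex:proca} the bound on the spin cannot be lowered.
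The two examples preceding it show that neither positivity nor causality can be dropped.

\subsection{Consequences and limitations}
For half-integer spin, positivity was assumed for the free equation only.
So the phenomenon found by Velo and Zwanziger cannot be avoided by any choice of equation or coupling:

\begin{cor}
Let a fermionic massive charged field have a positive free anticommutator and contain a particle of spin at least $\frac32$ and nonzero charge.
Then for all $k\in\mathbb N$ and $\delta>0$ there is a compactly supported weak potential $A$ with $\|A\|_k<\delta$ such that $P[A]$ is not Green hyperbolic.
\end{cor}

\begin{proof}
Otherwise the field would be causal and ghost-free after we increase $N$ and decrease $\varepsilon$.
This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}
Suppose that the field is coupled covariantly to a Yang--Mills potential with a compact connected structure group.
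Restricting to potentials with values in a line in the Lie algebra gives a charged field in the sense of Definition~\ref{def:field}.
If these fields are causal and ghost-free, then Theorem~\ref{thm:main} shows that all particles of spin greater than one transform trivially under the group.
\end{rem}

\begin{rem}
The potential used in the proof has the source $\Delta_yH\,du$, up to sign.
The theorem therefore says nothing about equations which are required to be causal only in constant or source-free fields, such as those in \cite{AN89,PR09b}.
Nor does it cover massless particles, infinitely many components or derivatives, or the back reaction of the field on the metric, which is present in supergravity.
Finally, we do not know whether in the bosonic case the positivity required in Definition~\ref{def:ghost}~(ii) follows from its special case $A=0$.
\end{rem}

\end{document}
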